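# Typical bottlenecks to vibrational energy flow: a classification in three degrees of freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** Computations on the OCS molecule place the bottlenecks between regular and chaotic vibration at frequency-halving bifurcations of two-dimensional tori. We classify all analytic Diophantine two-tori of a typical analytic Hamiltonian with three degrees of freedom, at any coupling strength. Each is uniformly hyperbolic, or nonresonant and almost reducible, or lies at a nondegenerate fold or frequency halving. A hyperbolic branch that does not break up can end only at one of these two bifurcations. There its Lyapunov exponent vanishes by a square-root law, and the rotation number is never noble.

---

Statistical rate theories assume that a molecule shares its vibrational energy among its modes before it reacts. When this fails, some structure in phase space is holding trajectories back. With two degrees of freedom, broken tori with noble rotation numbers play that role [1]. With three, Paškauskas, Chandre and Uzer [2] found numerically that it passes to two-dimensional tori. They followed families of such tori in OCS and saw them turn hyperbolic at frequency-halving bifurcations. They identified these points as the bottlenecks and proposed that the mechanism is generic. They also noticed mostly small integers in the continued fractions of the critical rotation numbers.

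Later computations found such families and their bifurcations in four-dimensional maps [3]. The rigorous theory [4,5] starts from a torus whose normal motion has constant coefficients, assumes nondegeneracy, and proves persistence. It does not say whether these are the only transitions at strong coupling, and there is reason for doubt. A linear quasiperiodic system can be critical or nonuniformly hyperbolic [6]. The stable and unstable directions of a torus have also been seen to collide while its Lyapunov exponent stays positive [7].

In this Letter we prove that typical Hamiltonians have no analytic Diophantine two-tori of these other kinds, and that the remaining bifurcations are nondegenerate. The linear input is Avila's global theory [6,8]. The main new step is that a torus of acceleration $\kappa$ imposes $2\kappa$ conditions on the Hamiltonian, while an energy shell offers only one free action with which to meet them. A link between nonreducibility and failure of continuation was found for forced one-dimensional maps in [9], and the number $2\kappa$ appears in related counts for Schrödinger operators [10]. Avila's theory was applied to invariant curves of twist maps in [11]. Our adapted frames are standard [12], and our notion of "typical" is a form of prevalence [13].

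We consider Hamiltonians $H=H_0+h$, where $H_0$ is any real-analytic function on an open set $\mathcal U\subset\mathbb R^6$. The term $h$ ranges over a separable Banach space $X$ of real-analytic functions containing the polynomials. Elements of $X$ are holomorphic on a fixed complex neighborhood of $\mathcal U$, and the norm controls their supremum on its compact subsets.

A subset of $X$ is *thin* if it is covered by countably many closed sets, each of which meets all translates of some finite-dimensional space of polynomials in Lebesgue null sets. Thin sets are meagre. Call $h$ *random* if it is a power series, almost surely convergent in $X$, whose coefficients are independent and have densities. By Fubini's theorem, a random $h$ avoids any given thin set almost surely.

A *torus* of energy $E$ is a real-analytic embedding $K:\mathbb T^2\to\{H=E\}$, where $\mathbb T=\mathbb R/\mathbb Z$, such that
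$$\partial_\nu K=X_H\circ K,\qquad \partial_\nu=\nu\cdot\partial_\theta,\qquad |k\cdot\nu|\ge\gamma|k|^{-\tau}\quad(0\ne k\in\mathbb Z^2)$$
for some $\gamma,\tau>0$. Its section $\theta_1=0$ is a loop with rotation number $\omega=\nu_2/\nu_1$, as in [2]. We write $\nu^\perp=(-\nu_2,\nu_1)$, and $\langle\cdot\rangle$ for the average over $\theta$.

Every torus is isotropic. Let $\mathbb J$ be the standard complex structure of $\mathbb R^6$. The *normal plane* is the orthogonal complement of the columns of $DK$ and $\mathbb J\,DK$. These planes form a complex line bundle with zero Chern class, so they have an analytic symplectic frame $W(\theta)$. We also allow frames with $W(\theta+k)=(-1)^{j\cdot k}W(\theta)$, where $j\in\{0,1\}^2$.

The matrix $V=\pm\mathbb J\,DK\,(DK^{T}DK)^{-1}$ completes $(DK,W)$ to a symplectic frame. Moser's homotopy argument, with the radial primitive, corrects $K+VI+Ww$ at second order to a symplectic chart $\Psi(\theta,I,w)$, where $w=(x,y)$. The construction is explicit and commutes with constant symplectic changes of $W$. It is Lipschitz in $(K,W)$ after a small loss of analyticity width. In this chart
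$$H=E+\nu\cdot I+\tfrac12 w\cdot S(\theta)w+I\cdot B(\theta)w+\tfrac12 I\cdot D(\theta)I+O(|(I,w)|^3).\tag{1}$$
The normal motion is $\dot w=A(\theta)w$, with
$$A=JS,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Let $\lambda$ be its Lyapunov exponent and $\rho$ its fibered rotation number [14]. The torus is

- *resonant* if $2\rho\in\mathbb Z^2\cdot\nu$;
- *hyperbolic* if the normal motion is uniformly hyperbolic;
- *parabolic* if $A\equiv\sigma N$ in some frame, with $N=\begin{pmatrix}0&1\\0&0\end{pmatrix}$ and $\sigma\in\{0,\pm1\}$.

At a parabolic torus with $\sigma\neq0$, give $x,y$ weight one and $I$ weight two. The homological operator $\partial_\nu+\sigma y\partial_x$ is invertible on nonzero Fourier modes. On the zero mode its range consists of the multiples of $y$. Two Birkhoff steps therefore give
$$H=E+\nu\cdot I+\tfrac12\sigma y^2+F(x,I)+(\text{weight}\ge5),\tag{2}$$
where
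$$F=\begin{cases}bx^3+(m\cdot I)x+(\text{weight }4), & j=0\quad\text{(fold)},\\[2pt] bx^4+(m\cdot I)x^2+\tfrac12I\cdot TI, & j\ne0\quad\text{(frequency halving)}.\end{cases}$$
Put $\mu=m\cdot\nu^\perp$ and, for a halving, $a=\nu^\perp\cdot T\nu^\perp$. We call a parabolic torus a *bottleneck* if $\sigma$, $b$, $\mu$ and, for a halving, $a$ are all nonzero.

**Theorem 1.** *(a) Fix $E$. For $h$ outside a thin set, every torus of energy $E$ is exactly one of the following:*

1. *hyperbolic;*
2. *nonresonant and almost reducible, with $\lambda=0$;*
3. *a bottleneck.*

*Moreover, the rotation number of every bottleneck of energy $E$ has unbounded partial quotients.*

*(b) For random $h$, almost surely, this trichotomy holds at all but countably many energies.*

**Theorem 2.** *Suppose the trichotomy holds for $H$ at energy $E$. Let tori $K_n$ of that energy converge in $C^1$ to a torus $K$.*

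*(a) If $\limsup\lambda_n>0$, then $K$ is hyperbolic.*

*(b) If the $K_n$ form a branch, meaning that they are hyperbolic and their unstable line fields lie in one homotopy class, then $K$ is hyperbolic or a bottleneck.*

*(c) Let $K$ be a bottleneck, let the $K_n$ have images different from that of $K$, and let the convergence be uniform on a complex strip. Then $\omega_n\ne\omega$ for large $n$, and*
$$\lambda_n^2=\max\{0,\,c(\omega_n-\omega)\}+o(|\omega_n-\omega|).\tag{3}$$
*Here $c=-6\sigma b\nu_1^2/\mu$ at a fold and $c=-2\sigma\mu\nu_1^2/a$ at a halving. For large $n$, $K_n$ is hyperbolic whenever $c(\omega_n-\omega)>0$.*

No smallness is assumed. An exceptional set is necessary, because any analytic $S(\theta)$ can be placed in Eq. (1).

We first recall the linear theory. Take a periodic frame, and let $\mathcal A(s)\in SL(2,\mathbb R)$ be the normal transfer matrix from $(0,s)$ to $(1,s+\omega)$. Let $\ell(\varepsilon)$ be the Lyapunov exponent of the cocycle $(\omega,\mathcal A(\cdot+i\varepsilon))$. We use three known results.

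**(F1)** [6] The function $\ell$ is even, convex and piecewise affine. The *acceleration* $\kappa=\ell'(0^+)/2\pi$ is a nonnegative integer. If $\kappa=0$ and $\ell(0)>0$, the cocycle is uniformly hyperbolic. If $\kappa>0$, then $\mathcal A(\cdot\pm i\varepsilon)$ is uniformly hyperbolic for all small $\varepsilon>0$.

**(F2)** [8] If $\kappa=0=\ell(0)$, the cocycle is almost reducible: analytic conjugacies bring it arbitrarily close to a constant on a fixed strip.

**(F3)** [15] Let $\omega$ be Diophantine and let the cocycle be close enough to a constant on a given strip. If its rotation number is resonant, or Diophantine with respect to $\omega$, it is analytically conjugate in $PSL(2,\mathbb R)$ to a constant.

Consider a resonant torus with $\kappa=0$ that is not hyperbolic. By (F1)–(F3) its cocycle is conjugate to a constant that is not hyperbolic. If that constant is elliptic, a further conjugacy by a rotation through $\pi ks$, for a suitable integer $k$, makes it $\pm1$. So it can be taken to be unipotent up to sign. Transport the conjugacy along the flow, compensate by a shear linear in time, and rescale. This gives a frame with $A\equiv\sigma N$, so the torus is parabolic.

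Theorem 1 thus requires us to exclude three things: tori with $\kappa>0$, parabolic tori that are not bottlenecks, and bottlenecks of bounded type. The first exclusion rests on an index formula. Let $\mathcal H$ be the Hardy space of periodic $\mathbb C^2$-valued functions on $|\mathrm{Im}\,s|<\varepsilon$, with squared norm $\sum_k|g_k|^2e^{4\pi\varepsilon|k|}$. Put
$$Lg(s)=g(s+\omega)-\mathcal A(s)g(s).$$

**Lemma 1.** *If $\kappa>0$ and $\varepsilon$ is small, then $L$ is bounded below on $\mathcal H$ and its range has codimension $2\kappa$. The lower bound is uniform for nearby $(\omega,\mathcal A)$.*

*Proof.* The norm of $\mathcal H$ is equivalent to the sum of the $L^2$ norms on the two boundary lines. By (F1), $L$ is invertible on $L^2$ of each line. Uniform hyperbolicity is open, so the inverses are locally uniformly bounded. This gives the lower bound.

The projections onto the modes $k\ge0$ and $k<0$ commute with $L$ up to compact operators. Hence the index of $L$ is the sum of two Toeplitz indices, one for each boundary line. Complex conjugation shows that these are equal.

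On one line, choose a continuous frame $M$ along the unstable and stable directions, with multipliers $|m_u|>1>|m_s|$. If $\mathsf S$ denotes the shift by $\omega$, then
$$L\,M=M(\cdot+\omega)\,\mathrm{diag}(\mathsf S-m_u,\ \mathsf S-m_s).$$
The indices of $M$ and $M(\cdot+\omega)$ cancel. Through invertible operators, $\mathsf S-m_s$ deforms to $\mathsf S$, which has index zero, and $\mathsf S-m_u$ deforms to $-m_u$. So the Toeplitz index is, up to sign, the winding number of $m_u$.

The splitting is holomorphic near the line, so $m_u$ can be chosen holomorphic without changing its winding. There $\ell=\int\log|m_u|$, and the slope of this integral is $-2\pi$ times the winding number. Hence $\operatorname{ind}L=\pm2\kappa$. Since $L$ is injective, the sign is negative. ∎

A solution of $\partial_\nu w-Aw=f$ satisfies $L\,w(0,\cdot)=\hat f$. Here $\hat f(s)$ is the integral of $f$ along the orbit from $(0,s)$ to $(1,s+\omega)$, propagated to the endpoint by the normal flow.

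As $f$ ranges over trigonometric polynomials, the functions $\hat f$ are dense in $\mathcal H$. Indeed, take $f=\varphi(\theta_1)e^{2\pi ik\theta_2}e$, with $e\in\mathbb C^2$ and $\varphi$ approaching a point mass at $1/2$. Then $\hat f$ approaches a fixed invertible holomorphic matrix times a nonzero multiple of $e^{2\pi iks}e$.

If $\kappa>0$, we can therefore choose real trigonometric polynomials $f_1,f_2$ with $\hat f_1,\hat f_2$ independent modulo the range of $L$. For this system and all nearby ones,
$$\|g\|_{\mathcal H}+|t|\le C\,\|Lg-t_1\hat f_1-t_2\hat f_2\|_{\mathcal H}.\tag{4}$$
Otherwise there would be a sequence of systems converging to this one, with left side $1$ and right side tending to $0$. Lemma 1 keeps $t$ away from zero along the sequence, and a weak limit contradicts the independence.

We now turn to the nonlinear problem. A *datum* is a tuple $z=(H,E,K,\nu,W)$. Divide the data into countably many classes by fixing $\gamma$, $\tau$, a width $R$, a bound for $\nu$, and a bound for $K$ and $W$ on $|\mathrm{Im}\,\theta|<R$. For parabolic data, $W$ is a frame with $A\equiv\sigma N$. For these we also fix $j$, $\sigma$ and the defect: a vanishing coefficient, or a bound on the partial quotients. Each class is a separable metric space, with $K$ and $W$ compared uniformly on the real torus.

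Fix a datum $z_0$ of one of the kinds listed in Table I, and a small closed neighborhood $\mathcal N$ of $z_0$ in its class. In the first row, $\mathcal N$ includes nearby data whatever their acceleration.

In the chart of $z_0$, write a nearby torus as $(\theta+\bar u,\bar v,\bar x,\bar y)$. A translation of $\theta$ arranges $\langle\bar u\rangle=0$; call such data *normalized*. By Montel's theorem, the pairs $(h,E)$ belonging to normalized data in $\mathcal N$ form a closed set $Z$.

Table I assigns to $z_0$ a vector $p$ of parameters and a list of probes $G_i$, written in the chart of $z_0$.

**Table I.** Parameters and probes. In the fourth and fifth rows the last probe matches the vanishing coefficient.

| Kind of torus | Parameters $p$ | Probes $G_i$ |
|---|---|---|
| $\kappa>0$ | $\langle\bar v_2\rangle$ | $f_1\cdot Jw,\ f_2\cdot Jw$ |
| $\sigma=0$, $j=0$ | $\langle\bar v_2\rangle,\langle\bar x\rangle,\langle\bar y\rangle$ | $x,\ y,\ x^2,\ xy,\ y^2$ |
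| $\sigma=0$, $j\ne0$ | $\langle\bar v_2\rangle$ | $x^2,\ xy,\ y^2$ |
| fold, $b\mu=0$ | $\langle\bar v_2\rangle,\langle\bar x\rangle$ | $x,\ x^2$, and $x^3$ or $(\nu_0^\perp\cdot I)x$ |
| halving, $b\mu a=0$ | $\langle\bar v_2\rangle$ | $x^2$, and $x^4$, $(\nu_0^\perp\cdot I)x^2$ or $(\nu_0^\perp\cdot I)^2$ |
| fold, bounded type | $\langle\bar v_2\rangle,\langle\bar x\rangle,\omega$ | $x,\ \nu_0^\perp\cdot I,\ x^2$ |
| halving, bounded type | $\langle\bar v_2\rangle,\omega$ | $\nu_0^\perp\cdot I,\ x^2$ |

For $j\neq0$ the probes are even in $w$, so they are single valued in phase space. Compact subsets of $\mathbb R^6$ are polynomially convex. By the Oka–Weil theorem, the torus has a complex neighborhood $\mathcal O$, depending only on the chart, on which each $G_i$ is a uniform limit of real polynomials. Choose polynomials $P_i$ with $|P_i-G_i|\le\eta$ on $\mathcal O$.

**Lemma 2.** *Take $\eta$, and then $\mathcal N$, small enough. If normalized data $z,z'\in\mathcal N$ satisfy $H'-H=P=\sum t_iP_i$, then*
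$$|t|\le C\,(|p'-p|+|E'-E|).\tag{5}$$

*Proof.* Write $K'$ as $(\theta+u,v,w)$ in the chart of $z$. Put $\xi=(u,v,w)$, and let $\Delta$ denote differences between $z'$ and $z$. By Eq. (1), invariance of $K'$ reads
$$\begin{aligned}\partial_\nu v&=-\partial_\theta P+Q,\qquad \nu\cdot v=\Delta E-P+Q,\\ \partial_\nu w-Aw&=J\partial_wP+JB^Tv+Q,\\ \partial_\nu u+\Delta\nu&=\partial_IP+Bw+Dv+Q.\end{aligned}\tag{6}$$
Here $P$ and its derivatives are evaluated at $(\theta,0,0)$, and $Q$ stands for various quadratic remainders.

Let $\|\cdot\|_r$ be the supremum on $|\mathrm{Im}\,\theta|\le r$, and put $\delta=\|\xi\|_r+|\Delta\nu|$. Solving Eqs. (6) below costs at most a fixed factor $\Lambda$ in width. Choose $r$ so small that $2\Lambda r\le R/4$ and that $K_0$ maps the strip of width $2\Lambda r$ into the interior of $\mathcal O$. In the first row of the table, take $\varepsilon=5(1+|\omega_0|)r$, with $r$ small enough for Lemma 1.

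The difference $K'-K$ is bounded on the strip of width $R$. The three-lines inequality therefore gives $\|\xi\|_{2\Lambda r}\le C\|\xi\|_r^{3/4}$. By Cauchy's estimate,
$$\|Q\|_{\Lambda r}\le C(\|\xi\|_{2\Lambda r}+|\Delta\nu|+|t|)\,\|\xi\|_{2\Lambda r}=o(\delta+|t|),$$
where $o$ refers to shrinking $\mathcal N$.

Write $\Theta$ for any quantity bounded by
$$C(|\Delta p|+|\Delta E|+\eta|t|)+o(\delta+|t|),$$
with $C$ independent of $\eta$. It suffices to prove $\delta+|t|=\Theta$.

The charts of $z$ and $z_0$ are close. Consequently $P=\sum t_iG_i+\Theta$ in the chart of $z$. For the same reason, $\langle u\rangle$, $\langle v_2\rangle$, and those averages of $w$ that correspond to entries of $p$, are all $\Theta$.

*Step 1: the actions.* All probes vanish at $I=w=0$. The first line of Eq. (6) gives $v-\langle v\rangle=\Theta$ and $\nu\cdot\langle v\rangle=\Theta$. Since $\nu_1\ne0$, we get $v=\Theta$.

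*Step 2: the normal position.* If $z_0$ has $\kappa>0$, the forcing of $w$ is $t_1f_1+t_2f_2+\Theta$. Equation (4) gives $t=\Theta$ and $w(0,\cdot)=\Theta$. Integration along the flow in complex time then gives $w=\Theta$.

In the parabolic cases, $\partial_\nu-\sigma N$ has a polynomially bounded inverse on nonzero modes. For $j\ne0$ the modes of $w$ lie in $\mathbb Z^2+j/2$, so $w=\Theta$.

For $j=0$ we also average the equation. If $\sigma\neq0$, its second component shows that the coefficient of the probe $x$ is $\Theta$, and its first shows that $\langle y\rangle=\Theta$. If $\sigma=0$, it shows that the coefficients of both linear probes are $\Theta$. The remaining averages of $w$ are controlled by $p$. Again $w=\Theta$.

*Step 3: the frequency.* Averaging the last line of Eq. (6) gives $\Delta\nu=t_*\nu_0^\perp+\Theta$. Here $t_*$ is the coefficient of the probe $\nu_0^\perp\cdot I$, or zero if that probe is absent. When it is present, $\omega$ is a parameter, and $\nu^\perp\cdot\Delta\nu=\nu_1\nu_1'\Delta\omega$ gives $t_*=\Theta$. Thus $\Delta\nu=\Theta$, then $u=\Theta$, and so $\delta=\Theta$. This completes the first row. The remaining steps take place on strips narrower than $r$.

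*Step 4: the normal frame.* Project $W$ onto the normal planes of $K'$ and normalize its area, obtaining $\widetilde W=W+O(\delta)$. The chart of $(K',\widetilde W)$ differs from that of $z$ by $O(\delta)$. So the normal matrix of $K'$ in this frame is
$$\widetilde A=\sigma N+J\partial_w^2P+\Theta.$$
Write $W'=\widetilde W(1+g)$. Then $g$ is periodic, $\det(1+g)=1$, $g=o(1)$, and
$$\partial_{\nu'}g-\sigma[N,g]=(\widetilde A-\sigma N)(1+g)=J\partial_w^2P+\Theta.\tag{7}$$
If $\sigma=0$, averaging shows that the coefficients of $x^2$, $xy$ and $y^2$ are $\Theta$. If $\sigma\ne0$, we use
$$[N,g]=\begin{pmatrix}g_{21}&g_{22}-g_{11}\\0&-g_{21}\end{pmatrix}.$$
The averaged lower left entry of Eq. (7) shows that the coefficient of $x^2$ is $\Theta$. This completes all rows except the fourth and fifth.

*Step 5: the nonlinear coefficients.* The right side of Eq. (7) is now $\Theta$. Hence $g-\langle g\rangle$, $\langle g_{21}\rangle$ and $\langle g_{22}-g_{11}\rangle$ are $\Theta$. The determinant condition gives $g=c_0N+\Theta$ for a constant $c_0$. Replacing $W'$ by $W'(1-c_0N)$, we obtain $W'-W=\Theta$.

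This shear preserves $\sigma y^2/2$ and does not change $b$, $\mu$ or $a$. Indeed, for a fold, $b$ and $m$ are averages of $y$-free coefficients of weight three. For a halving, the terms of weight three have no zero mode, so their removal is unique and commutes with the shear. Then $b$, $m$ and $T$ are averages of $y$-free coefficients of weight four.

With $G_n$ the last probe, we now have
$$H'\circ\Psi'=H\circ\Psi+t_nG_n+\Theta.$$
The coefficients $b,\mu,a$ are computed from finitely many Taylor coefficients by products, derivatives, averages and inversions of $\partial_\nu$. They are Lipschitz in those Taylor coefficients. They are also Lipschitz in $\nu$ within the class, because
$$\left|\frac1{k\cdot\nu}-\frac1{k\cdot\nu'}\right|\le\gamma^{-2}|k|^{2\tau+1}|\Delta\nu|.$$
Adding $t_nG_n$ changes $b$, $\mu$ or $a$ by $t_n$, $t_n\,\nu^\perp\!\cdot\nu_0^\perp$ or $2t_n(\nu^\perp\!\cdot\nu_0^\perp)^2$, respectively. The coefficient in question vanishes for both $z$ and $z'$. Therefore $t_n=\Theta$. ∎

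*Proof of Theorem 1.* Let $n$ be the number of probes and $d$ the number of parameters. Consider any translate of the span of the $P_i$, with coordinates $t$. By Eq. (5), the points of $Z$ in this translate have $t$ given by a Lipschitz function of $(p,E)$, defined on a bounded set.

Fix $E$. In the first five rows of Table I we have $d<n$, so the image is null. In the last two rows $d=n$, but $\omega$ is confined to a null set, so the image is again null. The section of $Z$ at energy $E$ is therefore thin.

Every datum close enough to $z_0$ has a normalized translate in $\mathcal N$. By separability, countably many such neighborhoods cover all the data to be excluded. This proves (a).

For (b), let $E$ vary. In the first five rows $d+1\le n$. By the area formula for Lipschitz maps, almost every $t$ has finitely many preimages $(p,E)$. Since $Z$ is closed, the set of $h$ with infinitely many energies in $Z$ is Borel. By Fubini's theorem it has probability zero. A countable union gives (b). ∎

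*Proof of Theorem 2.* (a) The exponent $\lambda$ is an infimum of finite-time averages, each continuous under $C^1$ convergence of the tori. It is therefore upper semicontinuous. So $\lambda(K)>0$, and the trichotomy makes $K$ hyperbolic.

(b) Use convergent periodic frames. If the unstable lines have homotopy class $k\in\mathbb Z^2$, then $2\rho_n=k\cdot\nu_n$. The fibered rotation number is continuous at a uniquely ergodic base flow [14], so $2\rho=k\cdot\nu$. Thus $K$ is resonant, which excludes the second alternative.

(c) Write $K_n$ in the chart of Eq. (2), with $\langle u\rangle=0$, and define $\delta>0$ as in Lemma 2. Equations (6) hold with $P=\Delta E=0$ and $Q=o(\delta)$, and now have constant coefficients. Solving successively for $v,y,x,u$ shows that each is constant up to $o(\delta)$. In particular $v=\alpha\nu^\perp+o(\delta)$ for a scalar $\alpha$.

At a halving, $w=o(\delta)$ and $\Delta\nu=\alpha T\nu^\perp+o(\delta)$. Hence $\delta\asymp|\alpha|$, and along $K_n$,
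$$\nu_1^2\Delta\omega=a\alpha+o(\delta),\qquad F_{xx}=2\mu\alpha+o(\delta).$$

At a fold, the averaged equation for $y$ gives $\mu\alpha=o(\delta)$, and that for $x$ gives $y=o(\delta)$. With $\beta=\langle x\rangle$ we have $\Delta\nu=\beta m+o(\delta)$. Hence $\delta\asymp|\beta|$, and
$$\nu_1^2\Delta\omega=\mu\beta+o(\delta),\qquad F_{xx}=6b\beta+o(\delta).$$

In both cases $\delta\asymp|\Delta\omega|$ and $-\sigma F_{xx}=c\,\Delta\omega+o(\delta)$.

By Cauchy's estimate, the tangent planes of $K_n$ are $o(\delta)$-close to the $\theta$-plane. The terms of weight at least five contribute $O(\delta^2)$ to the Hessian in $w$. So the normal matrix of $K_n$ is
$$\begin{pmatrix}0&\sigma\\ \sigma c\,\Delta\omega&0\end{pmatrix}+o(\delta).$$
Rescale $y$ by $\sqrt\delta$ and time by $1/\sqrt\delta$. The system becomes a uniform $o(1)$ perturbation of a constant one whose eigenvalues $\pm\sqrt{c\,\Delta\omega/\delta}$ are bounded away from zero and infinity. If they are real, uniform hyperbolicity persists and the exponent changes by $o(1)$. If they are imaginary, the exponent is $o(1)$. Undoing the scaling gives Eq. (3). ∎

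In conclusion, the transition observed in [2] is one of only two by which a branch of analytic Diophantine tori in a typical system can lose hyperbolicity and survive. The other is the fold. Equation (3) makes the trapping scale $\lambda^{-1}$ of [2] diverge as $|\omega-\omega^c|^{-1/2}$ near a bottleneck with rotation number $\omega^c$. The small partial quotients seen there cannot continue indefinitely in a typical system, so the analogy with noble tori does not carry over. By Theorem 2(a), a collision of invariant directions at positive exponent [7] cannot take place on an analytic Diophantine limit torus.

More broadly, these results say that the existence of an analytic torus is itself a strong restriction on its normal dynamics. They concern typical Hamiltonians and do not certify the particular OCS potential. Our perturbations may depend on the momenta and break time reversal, so perturbations of the potential alone need a separate treatment. Tori that are not analytic or not Diophantine, and the global transport between bottlenecks, also lie outside the theorems.
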